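\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\ve{\varepsilon}\def\fj{\mathfrak{j}}\def\fL{\mathfrak{L}}
\def\cB{\mathcal{B}}\def\cS{\mathcal{S}}
\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Sel}{Sel}

\title[Counting theorems for octahedral number fields]{Binary forms and counting theorems for octahedral number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a cubic field. We estimate the mean size of the $2$-torsion in its class group when the partially ramified and the totally ramified primes of $K$ are bounded independently. From this estimate we deduce Malle's conjecture, with a power saving, for Galois extensions of $\Q$ whose group is the binary octahedral or the binary tetrahedral group. We also show that $O(X^{4/3+\ve})$ quartic fields have product of ramified primes at most $X$, and that $O(X^{1/11+\ve})$ Galois $S_4$-fields have discriminant at most $X$.
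\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $K$ be a cubic field and put $h(K)=\#\Cl(K)[2]$. This number governs the quartic fields with cubic resolvent $K$, and hence the number fields whose Galois group is $S_4$ or a central extension of it. The natural orderings of such fields weight the ramified primes of $K$ differently from $\Disc K$. Our aim is to bound the mean of $h(K)$ in a form which applies to all of these orderings. The chief application is Malle's conjecture for the binary octahedral group.

Throughout, $\ve>0$ is arbitrary, and implied constants may depend on it.

\subsection{Mean value estimate}

Let $f(K)$ be the product of the primes $p\ge5$ which are totally ramified in $K$, and $d(K)$ the product of the other ramified primes $p\geq 5$. Then $|\Disc K|\asymp d(K)f(K)^2$. For $D,C\ge1$, set
\[
S(D,C)=\sum_{d(K)\le D,\ f(K)\le C}h(K).
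\]
This sum has $O((DC)^{1+\ve})$ terms. Indeed, by class field theory there are $O(f^\ve\,\#\Cl(k)[3])$ cubic fields with quadratic resolvent $k$ and $f(K)=f$, and $\#\Cl(k)[3]$ is bounded on average \cite{DH}.

\begin{thm}\label{thm:main}
We have $S(D,C)\ll (DC)^{1+\ve}\min(D,\,C^{1/2})$.
\end{thm}
\begin{proof}
The bound with the factor $D$ is Theorem \ref{thm:pencil}. By Theorem \ref{thm:second}, the sum of $h(K)^2$ over the same fields is $O((DC^2)^{1+\ve})$. Cauchy's inequality then gives the bound with the factor $C^{1/2}$.
\end{proof}

\subsection{Counting theorems}

Let $M/\Q$ be Galois with group $A_4$ or $S_4$, and let $K$ be a cubic subfield. Write $d=d(K)$ and $f=f(K)$, and let $r$ be the product of the primes $p\ge5$ which ramify in $M$ but not in $K$.

The field $M$ is the Galois closure of an extension $K(\sqrt\delta)$ unramified outside $6dfr$. For given $K$ and $r$ there are $O(h(K)(dfr)^\ve)$ such extensions. Hence, for each $0\le\lambda\le1$, Theorem \ref{thm:main} gives
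\begin{equation}\label{eq:count}
\#\{M : d\le D,\ f\le C,\ r\le R\}\ll (DCR)^\ve D^{1+\lambda}C^{(3-\lambda)/2}R .
\end{equation}

For a finite group $G$, let $N(G,X)$ be the number of Galois extensions of $\Q$ with group $G$ and absolute discriminant at most $X$. Let $2O$ and $2T\cong\mathrm{SL}_2(\mathbb F_3)$ be the binary octahedral and the binary tetrahedral group, of orders $48$ and $24$. Each has a unique involution $-1$, and the quotients by $\{\pm1\}$ are $S_4$ and $A_4$. The next theorem is Malle's conjecture \cite{Ma} for these groups in their regular representations.

\begin{thm}\label{thm:malle}
There are constants $c_O,c_T>0$ such that
\[
N(2O,X)=c_OX^{1/24}+O(X^{1/25+\ve}),\qquad N(2T,X)=c_TX^{1/12}+O(X^{1/16+\ve}).
\]
\end{thm}
\begin{proof}
Let $G$ be either group. It suffices to count surjections $\varphi\colon\mathrm{Gal}(\overline\Q/\Q)\to G$. Write $\Disc\varphi$ for the absolute discriminant of the associated field, and $M$ for the fixed field of $\{\pm1\}$. Call $\varphi$ minimal if it is unramified outside $6dfr$. Each $M$ comes from $O((dfr)^\ve)$ minimal surjections.

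A tame prime with inertia group of order $e$ occurs in $\Disc\varphi$ with exponent $\#G\,(1-1/e)$. Since $-1$ is the only involution, we have $e\ge4$ for $p\mid dr$. For $p\mid f$ we have $e\ge3$.

Thus $\Disc\varphi\ge d^{36}f^{32}r^{36}$ for $G=2O$. We apply \eqref{eq:count} in dyadic ranges with $\lambda=11/25$. For $G=2T$ we have $d=1$ and $\Disc\varphi\ge f^{16}r^{18}$, and we take $\lambda=1$. We obtain
\begin{equation}\label{eq:minimal}
\#\{\varphi\text{ minimal}:\Disc\varphi\le X\}\ll X^{\vartheta+\ve},
\end{equation}
where $\vartheta=1/25$ for $2O$ and $\vartheta=1/16$ for $2T$.

Put $a=\#G/2$, so that $1/(2a)<\vartheta<1/a$. The extension $G\to G/\{\pm1\}$ does not split, so a quadratic twist of a surjection is surjective. Therefore every surjection is uniquely of the form $\varphi\chi_n$. Here $\varphi$ is minimal, $n$ is squarefree and prime to $6dfr$, and $\chi_n$ is the real primitive character of conductor $n$. We have $\Disc(\varphi\chi_n)=n^a\Disc\varphi$.

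The number of such $n\le Y$ is $\rho_\varphi Y+O((dfr)^\ve Y^{1/2})$, where $0<\rho_\varphi\le1$. Take $Y=(X/\Disc\varphi)^{1/a}$ and sum over minimal $\varphi$ with $\Disc\varphi\le X$. By \eqref{eq:minimal}, the number of surjections is
\[
X^{1/a}\sum_{\varphi\text{ minimal}}\rho_\varphi(\Disc\varphi)^{-1/a}+O(X^{\vartheta+\ve}),
\]
and the series converges. It is nonempty because solvable groups occur as Galois groups over $\Q$.
\end{proof}

The argument for $2O$ requires $1/3<\lambda<1/2$. So neither of the two bounds in Theorem \ref{thm:main} would suffice alone.

\begin{thm}\label{thm:quartic}
The number of quartic fields whose ramified primes have product at most $X$ is $O(X^{4/3+\ve})$. Moreover, $N(S_4,X)\ll X^{1/11+\ve}$.
\end{thm}
\begin{proof}
Quartic fields with a quadratic subfield contribute $O(X^{1+\ve})$ by genus theory. For the others we have $dfr\le X$, and we use \eqref{eq:count} with $\lambda=1/3$. A Galois $S_4$-field has discriminant at least $d^{12}f^{16}r^{12}$, and here we use $\lambda=1/11$.
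\end{proof}

The conjectured exponents in Theorem \ref{thm:quartic} are $1$ and $1/12$. We do not reach them.

\subsection{Prior studies on octahedral fields}

The passage from quartic fields to $h(K)$ goes back to Baily \cite{Ba}. Bhargava \cite{Bh} found the mean of $h(K)$ for cubic fields ordered by discriminant. Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BSTTTZ} proved $h(K)\ll|\Disc K|^{0.2785}$. Together these results give Theorem \ref{thm:main} with the last factor replaced by $\min(C,(DC^2)^{0.2785})$. That yields the exponents $1.557$ and $0.1024$ in Theorem \ref{thm:quartic}, and it is too weak for either part of Theorem \ref{thm:malle}.

Shankar and Thorne \cite{ST} counted cubic fields with general weights on $d$ and $f$, without the factor $h(K)$. Bhargava, Shankar and Swaminathan \cite{BSS} bounded the second moment of $h(K)$ for monogenized cubic fields. Loughran and Paterson \cite{LP} proved Malle's lower bound for $A_4$-quartic fields.

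Summation over central twists is a known device. Koymans and Pagano \cite{KP} use it for nilpotent groups, and Alberts, Lemke Oliver, Wang and Wood \cite{ALWW} treat general abelian normal subgroups. What it requires here is the estimate \eqref{eq:minimal}.

We take two further ideas from earlier work. The representation of a $2$-torsion class by a small generator of the square of an ideal is from \cite{BSTTTZ}. Cubic forms with a fixed Hessian up to scaling were counted by Bhargava and Shnidman \cite{BS}.

\subsection{Organization of this paper}

In \S\ref{sec:prelim} we encode a cubic field and a $2$-torsion class by a binary cubic form $F$ and a small binary quadratic form $q$. Both halves of Theorem \ref{thm:main} come from showing that two quadratic forms nearly determine $F$. In \S\ref{sec:second} they are the forms of two classes. In \S\ref{sec:pencil} they are the form of one class and the Hessian of $F$.

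\section{Preliminaries}\label{sec:prelim}

\subsection{Binary forms}

Let $T\ge2$ and $t\geq 1$ be powers of $2$ with $t^3\ll T$, and put $Q=T^{2/3}$. A form means a binary form. Let $\|G\|$ be the Euclidean length of the coefficient vector of $G(tx,y/t)$. For forms of bounded degree we have $\|GG'\|\asymp\|G\|\,\|G'\|$.

A quadratic form $g$ of discriminant $\Delta(g)$ satisfies $\|g\|^2\gg|\Delta(g)|$. The integral linear forms make up a plane lattice of covolume $1$ and minimum $1/t$. Hence $O(1+B^2)$ primitive ones have norm at most $B$. All integers below are of size $T^{O(1)}$, and we use the divisor bound freely.

\begin{lem}\label{lem:disc}
Let $\Delta\ne0$ and $B\ll Q$. Among the integral quadratic forms $g$ with $\Delta(g)=\Delta$ and $\|g\|\le B$, there are $O(T^\ve B)$ with $g(1,0)\neq0$. There are $O(Bt^2)$ with $g(1,0)=0$, and these occur only if $\Delta$ is a square.
\end{lem}
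\begin{proof}
The coefficients satisfy $|\alpha|\le B/t^2$, $|\beta|\le B$ and $|\gamma|\le Bt^2$. If $\beta^2\ne\Delta$, then $\alpha$ and $\gamma$ divide $\beta^2-\Delta$. Otherwise $\alpha\gamma=0$.
\end{proof}

\subsection{Cubic fields}

Let $\cB=\cB(T,t)$ be the set of integral cubic forms $F$ which correspond to the ring of integers of a cubic field and satisfy
\[
T^4\le|\Disc F|<16T^4,\qquad \|F\|\le c_0T.
\]
Here $c_0$ is a large absolute constant.

\begin{lem}\label{lem:reduction}
Every cubic field with $T^4\le|\Disc K|<16T^4$ corresponds, for some $t$, to at least $t^2$ forms in $\cB(T,t)$.
\end{lem}
\begin{proof}
Real cubic forms of nonzero discriminant form two $\mathrm{GL}_2(\R)$-orbits. Reduction theory for $\mathrm{SL}_2(\Z)$ therefore gives a form $F$ for $K$ and a power of two $t\ge1$ with $\|F\|\ll T$. Since $F(1,0)\ne0$, we have $t^3\ll T$. The forms $F(x+jy,y)$ with $0\le j<t^2$ are distinct and have norm $O(T)$.
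\end{proof}

For a primitive form $G$, let $Z(G)\subset\mathbb P^1_\Z$ be its zero scheme. It is the spectrum of a ring of discriminant $\Disc G$; see \cite{Wo}. For $F\in\cB$ we have $Z(F)=\operatorname{Spec}\mathcal O_K$.

Let $\theta\in K$ be the root of $F(x,1)$, and write $G(\theta)=G(\theta,1)$. The fractional ideal $\fj=(1,\theta)$ has norm $1/|F(1,0)|$. The map $G\mapsto G(\theta)$ sends integral forms of degree $k$ into $\fj^k$, bijectively for $k=2$.

Let $\theta_1,\theta_2,\theta_3$ be the conjugates of $\theta$. Set $\lambda_j=\|x-\theta_jy\|^{-1}$ and $\xi_j=\lambda_j(\theta_j,1)$. Then $|G(\xi_j)|\ll\|G\|$ and $|F(1,0)|\asymp T\lambda_1\lambda_2\lambda_3$. It follows that
\begin{equation}\label{eq:norm}
\mathrm N(G(\theta)\fj^{-k})=|\Res(F,G)|\asymp T^k\prod_j|G(\xi_j)|\qquad(k=\deg G).
\end{equation}
Since $|\Disc F|\asymp\|F\|^4$, we have $|\det(\xi_i,\xi_j)|\gg1$ for $i\ne j$. Hence $\|q\|\asymp\max_j|q(\xi_j)|$ for quadratic forms $q$.

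\subsection{Selmer classes}

Let $\Sel(K)\subset K^\times/K^{\times2}$ consist of the classes all of whose valuations are even. It surjects onto $\Cl(K)[2]$. An integral quadratic form $q$ \emph{represents} $\delta\in\Sel(K)$ if $q(\theta)\in\delta K^{\times2}$. Let $\mu_F(\delta)$ be the least norm of such a form. We always write $q=cg$ with $c\ge1$ and $g$ primitive.

\begin{lem}\label{lem:selmer}
Let $F\in\cB$, and let $\delta\in K^\times$ define a class in $\Sel(K)$.
\begin{itemize}
\item[(1)] We have $\mu_F(\delta)\ll Q$. The number of $z\in K$ with $\delta z^2\in\fj^2$ and $\max_j\lambda_j^2|\delta_jz_j^2|\le B$ is
\[
\ll 1+B/\mu_F(\delta)+B^{3/2}/T.
\]
\item[(2)] A form of discriminant $0$ can represent only $\pm1$. Proportional forms represent the same class up to sign.
\item[(3)] If $cg$ represents $\delta\ne\pm1$, then $F$ vanishes to even order at each closed point of $Z(g)$ above a prime $p\nmid c\Delta(g)$.
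\item[(4)] If $cg$ represents $\delta$ and has least norm, then $c$ is a product of distinct primes ramified in $K$.
\end{itemize}
\end{lem}
\begin{proof}
(1) The elements with $\delta z^2\in\fj^2$ form the ideal $\fj\,(\delta)^{-1/2}$. Under $z\mapsto(\lambda_j|\delta_j|^{1/2}z_j)_j$ it becomes a lattice of rank $3$. Its covolume is $\asymp T^2\lambda_1\lambda_2\lambda_3/|F(1,0)|\asymp T$, and its minimum is $\asymp\mu_F(\delta)^{1/2}$. Both claims follow from Minkowski's theorems.

(2) If a rational number lies in $\Sel(K)$, then taking norms shows that it is a square up to sign.

(3) Both $Z(F)$ and $Z(g)$ are regular above $p$. At a common point, the order of $F$ on $Z(g)$ and the order of $g$ on $Z(F)$ both equal the length of the intersection. The second order is even.

(4) Minimality forces $c$ to be squarefree. If an unramified prime $p$ divides the square ideal $cg(\theta)\fj^{-2}$, then so does $p^2$, and this gives $p^2\mid c$.
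\end{proof}

\section{Cubic forms with two given Selmer classes}\label{sec:second}

\begin{thm}\label{thm:second}
We have $\sum_{|\Disc K|\le X}h(K)^2\ll X^{1+\ve}$.
\end{thm}

The proof is completed in \S\ref{sec:proofsecond}.

\subsection{Square roots modulo a form}

For a primitive quadratic form $g$ with $\Delta(g)\ne0$, let $\omega_p(g)$ be the $p$-part of the conductor of the order of discriminant $\Delta(g)$. Put $\omega_\infty(g)=\|g\|\,|\Delta(g)|^{-1/2}$. For a linear form, put $\omega_v=1$ at every place $v$.

In this subsection, $g$ is a primitive form of degree $3$ or $4$ without repeated factors, and $\|g\|\le T^{O(1)}$. For each place $v$ of $\Q$, we are given a factorization $g=g_{1,v}g_{2,v}$ into integral forms of degree at most $2$. Set
\[
W=\prod_v\omega_v(g_{1,v})\,\omega_v(g_{2,v}).
\]
Let $E$ be the \'etale $\Q$-algebra of functions on $Z(g)_\Q$.

\begin{lem}\label{lem:root}
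Let $\cS\subset\cB$, and suppose that $F'/F$ is a square in $E$ for all $F,F'\in\cS$. Then $\cS$ can be divided into $O(T^\ve W)$ classes with the following property. For $F,F'$ in the same class, there are an integral cubic form $P$ and a real cubic form $P^*$ such that
\[
g\mid P^2-4FF',\qquad g\mid P-P^*,\qquad \|P^*\|\ll T.
\]
\end{lem}
\begin{proof}
Fix $F_0\in\cS$, and choose $\beta(F)\in E^\times$ with $\beta(F)^2=F/F_0$. For a pair $F,F'$ put $\gamma=\beta(F')/\beta(F)$. Then $s=2F\gamma$ is a section of $\mathcal O(3)$ on $Z(g)_\Q$, and $s^2=4FF'$. We refine the partition until $s$ is integral and bounded.

\emph{Finite places.} Put $N=2\Disc g$. At $p\nmid N$ the scheme $Z(g)$ is normal, so $s$ is integral there.

The divisor of $F$ on the normalization of $Z(g)$ is effective, of norm $T^{O(1)}$. By Rankin's trick, its part above $N$ has $O(T^\ve)$ possibilities. Fixing this part makes $\gamma$ a unit of the maximal order at every $p\mid N$.

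For $p\mid N$, write $Z(g_{i,p})_{\Z_p}=\operatorname{Spec}A_i$, and let $\gamma_i$ be the restriction of $\gamma$ to $A_i\otimes\Q$. The index of $A_i^\times$ in the units of the maximal order is at most $2\omega_p(g_{i,p})$. After division into $O(T^\ve\prod_p\omega_p(g_{1,p})\omega_p(g_{2,p}))$ classes, we may thus assume that $\gamma_i\in A_i^\times$ for all $p\mid N$. We may also assume that $\gamma_i\in1+4A_i$ for $p=2$.

A section on $Z(g)_{\Z_p}$ is a pair of sections on the two schemes $\operatorname{Spec}A_i$ which agree on their intersection. Let $A$ be a local ring of that intersection. In $A$ we have $F\gamma_1^2=F'=F\gamma_2^2$, so that
\[
F(\gamma_1-\gamma_2)(\gamma_1+\gamma_2)=0.
\]
We need $2F\gamma_1=2F\gamma_2$ in $A$. This is clear if $F=0$ in $A$. It also holds for $p=2$, since then $\gamma_1+\gamma_2\in2A^\times$.

In the remaining case $\gamma_1/\gamma_2$ is $\pm1$ in the residue field. The signs for $(F,F')$ and $(F',F'')$ multiply to the sign for $(F,F'')$. So we can make the sign $+1$ by dividing each class in two. Then $\gamma_1+\gamma_2$ is a unit, and the required equality follows. These divisions cost a factor $O(T^\ve)$ in total.

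Now $s$ is a section over $Z(g)$. As $H^1(\mathbb P^1_\Z,\mathcal O(3-\deg g))=0$, it is the restriction of an integral cubic form $P$.

\emph{The infinite place.} Substitute $(tx,y/t)$, and then make a unitary change of variables which puts the roots of $g$ in a fixed disc $|z|\le\rho$. The values of $\beta(F)$ at these roots have modulus between $T^{-O(1)}$ and $T^{O(1)}$. Hence, for a small fixed $\eta>0$, division into $O(T^\ve)$ classes gives $|\gamma-1|\le\eta$ at all roots.

Suppose that $g_{i,\infty}$ is quadratic, with roots $\alpha,\alpha'$. Then $|\alpha-\alpha'|\asymp\omega_\infty(g_{i,\infty})^{-1}$, and the ratio of the values of $\beta(F)$ at $\alpha$ and $\alpha'$ is real or of modulus one. So division into $O(\omega_\infty(g_{i,\infty})\log T)$ further classes gives $|\gamma(\alpha)-\gamma(\alpha')|\le\eta|\alpha-\alpha'|$.

Thus $\gamma$ agrees on the roots of $g_{i,\infty}$ with a polynomial $\gamma_i$ satisfying $|\gamma_i-1|\le1/2$ for $|z|\le2\rho$. The function
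\[
2\,\frac{F'+F\gamma_1\gamma_2}{\gamma_1+\gamma_2}
\]
is holomorphic and $O(T)$ on that disc, and it equals $s$ at the roots of $g$. By Hermite's integral formula, its interpolation polynomial at these roots has coefficients $O(T)$. Return to the original variables and take the real part. This gives $P^*$.
\end{proof}

\subsection{Forms with prescribed representatives}

Let $q_1=c_1g_1$ and $q_2=c_2g_2$ be non-proportional integral quadratic forms of nonzero discriminant and norm $O(Q)$. Let $g$ be the least common multiple of $g_1$ and $g_2$. Choose factorizations of $g$ as above, with weight $W$.

Let $\cS(q_1,q_2)$ be the set of $F\in\cB$ for which $q_1,q_2$ represent Selmer classes $\delta_1,\delta_2$ satisfying
\begin{equation}\label{eq:order}
\mu_F(\delta_1\delta_2)\ge\max(\|q_1\|,\|q_2\|).
\end{equation}

\begin{prop}\label{prop:cell}
We have
\[
\#\cS(q_1,q_2)\ll T^{\ve}W\|g\|^{-3/2}\times
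\begin{cases}T^2&\text{if }\deg g=4,\\ T^{5/2}(1+\|g\|/T)&\text{if }\deg g=3.\end{cases}
\]
\end{prop}
\begin{proof}
The algebra $E$ is a product of fields of degree at most $2$. By Lemma \ref{lem:selmer}(3) and genus theory, the quotients $F'/F$ lie in $O(T^\ve)$ square classes of $E$. It is therefore enough to bound the size of one class of Lemma \ref{lem:root}. Fix a member $F$ of that class.

Put $k=q_1q_2/g$, an integral form of degree $\kappa=4-\deg g$. Consider the fractional ideals
\[
\fL=\{z\in K: z^2\in g(\theta)\fj^{2+\kappa}\}\ \supset\ \fL'=\{z\in K:z^2\in q_1(\theta)q_2(\theta)\fj^2\}.
\]
Let $\Lambda$ be the lattice of integral cubic forms $P$ with $P(\theta)\in\fL$. For a large constant $c$, let $\Omega$ be the symmetric convex set of real cubic forms satisfying
\[
\|P\|\le cT,\qquad |P(\xi_j)|^2\le c\,T^2|g(\xi_j)|/\|g\|\quad(j=1,2,3).
\]
Let $P,P^*$ be the forms attached to a member $F'$ of the class. Then $P\in\Lambda$, since $(P^2-4FF')/g$ is integral. Also $P^*\in\Omega$, since $(P^{*2}-4FF')/g$ has norm $O(T^2/\|g\|)$.

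We claim that every translate of $\Omega$ contains
\begin{equation}\label{eq:omega}
O(T^{2+\kappa/2}\|g\|^{-3/2})
\end{equation}
points of $\Lambda$. The map $P\mapsto z=P(\theta)$ has kernel $\Z F$, so its fibres in such a translate are bounded.

Put $m=\|q_1\|\|q_2\|\asymp\|g\|\|k\|$ and $B=T^2/m$. Apply Lemma \ref{lem:selmer}(1) with $\delta=(q_1(\theta)q_2(\theta))^{-1}$. By \eqref{eq:order} and $m\ll Q^2$, each translate of the box $\max_j\lambda_j^2|\delta_jz_j^2|\le B$ contains
\[
\ll 1+B/m^{1/2}+B^{3/2}/T\ll T^2m^{-3/2}
\]
points of $\fL'$.

On the image of $\Omega$ we have $\lambda_j^2|\delta_jz_j^2|\ll B\|k\|/|k(\xi_j)|$. So this image is covered by $O(\prod_j(\|k\|/|k(\xi_j)|)^{1/2})$ translates of the box. Moreover $q_1(\theta)q_2(\theta)\fj^2$ is the square of $\fL'$, so \eqref{eq:norm} gives
\[
[\fL:\fL']\ll\Bigl(T^\kappa\prod_j|k(\xi_j)|\Bigr)^{1/2}.
\]
The product of these three bounds is $T^{2+\kappa/2}\|k\|^{3/2}m^{-3/2}$. This proves \eqref{eq:omega}.

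Note that $P$ determines $F'$ modulo $g$. If $\deg g=4$, then $P=P^*$ and $P$ determines $F'$. The result follows in this case.

If $\deg g=3$, put $n=1+T/\|g\|$. Each $F'$ gives at least $n$ forms $P+jg\in\Lambda$ in the set $\Omega+[-n,n]g$, and each such form arises from $O(n)$ forms $F'$. Since $(T/\|g\|)g\in\Omega$, this set is covered by $O(1+\|g\|/T)$ translates of $\Omega$. Now apply \eqref{eq:omega}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:second}}\label{sec:proofsecond}

For $F\in\cB$, consider the triples $\delta_1,\delta_2,\delta_3\in\Sel(K)\setminus\{\pm1\}$ with product $1$. Their number is $(\#\Sel(K)-2)(\#\Sel(K)-4)$. By symmetry, $\mu_F(\delta_3)$ is the largest of the three minima for at least a third of them.

For such a triple, choose representatives $q_1,q_2$ of $\delta_1,\delta_2$ of least norm. By Lemma \ref{lem:selmer} they satisfy the hypotheses above, and $F\in\cS(q_1,q_2)$. There are $O(T^4)$ cubic fields with $|\Disc K|<16T^4$, and $O(\log T)$ values of $t$. By Lemma \ref{lem:reduction}, it remains to show that
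\begin{equation}\label{eq:goal}
\sum_{q_1,q_2}\#\cS(q_1,q_2)\ll t^2T^{4+\ve}.
\end{equation}

\subsubsection{The case that $g_1$ and $g_2$ are coprime}
Use the factorization $g=g_1g_2$ at every place. Then $W=\omega(g_1)\omega(g_2)$, where $\omega(g_i)=\|g_i\|\,|\Delta_0|^{-1/2}$ and $\Delta_0$ is the discriminant of the maximal order attached to $\Delta(g_i)$.

We have $\sum_{0<|\Delta|\ll B^2}|\Delta_0|^{-1/2}\ll T^\ve B$. Lemma \ref{lem:disc} therefore gives
\[
\sum_{\|g_i\|\le B,\ g_i(1,0)\neq0}\omega(g_i)\ll T^\ve B^3.
\]
Consequently the sum of $\omega(g_i)\|g_i\|^{-3/2}$ over all $q_i$ with $q_i(1,0)\ne0$ is
\[
\ll T^\ve\sum_{c\geq 1}(Q/c)^{3/2}\ll T^{1+\ve}.
\]
For the forms with $q_i(1,0)=0$, both bounds hold with an extra factor $t^2$. At most one of two coprime forms is of this kind. Proposition \ref{prop:cell} gives \eqref{eq:goal} for these pairs.

\subsubsection{The case of a common linear factor}
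Write $g_i=l\,l_i$, so that $g=l\,l_1l_2$. Restrict the norms of the three linear forms to dyadic intervals. Name them $u,u',u''$, where $u$ is the shortest, and let their norms be $\asymp s,s',s''$. Put $r'=|\Res(u,u')|$ and $r''=|\Res(u,u'')|$.

At each place take $uu'$ or $uu''$ as the quadratic factor, whichever has the smaller $\omega_v$. Then
\[
W\ll\gcd(r',r'')\Bigl(\frac{s^2s's''}{r'r''}\Bigr)^{1/2}.
\]
There are $O(1+s^2)=O(t^2s^2)$ choices for $u$. Given $u$, $r'$ and $r''$, there are $O(s's''/s^2)$ choices for $(u',u'')$. Summing over $1\le r'\ll ss'$ and $1\le r''\ll ss''$, we find
\[
\sum W\ll T^\ve t^2(ss's'')^2.
\]

Let $L\asymp\|l\|$ and $G=ss's''\asymp\|g\|$. Then $LG\asymp\|g_1\|\|g_2\|$, so $1\ll LG\ll Q^2$. There are $O(Q^2/(LG))$ choices for $(c_1,c_2)$. By Proposition \ref{prop:cell}, the contribution of this dyadic range is
\[
\ll T^\ve t^2G^2\cdot\frac{Q^2}{LG}\cdot\frac{T^{5/2}}{G^{3/2}}\Bigl(1+\frac GT\Bigr)
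\ll T^\ve t^2\bigl(T^{23/6}L^{-1/2}+T^{7/2}L^{-3/2}\bigr).
\]
Since $1/L\ll t\ll T^{1/3}$, this is $O(t^2T^{4+\ve})$. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:second}.

\section{Cubic forms with a given Hessian}\label{sec:pencil}

\begin{thm}\label{thm:pencil}
We have $S(D,C)\ll(DC)^\ve D^2C$.
\end{thm}

The proof is completed in \S\ref{sec:proofpencil}.

\subsection{Conics}

We use the following uniform bound \cite[Theorem 3]{HB}. For $B_1,B_2,B_3\geq 1$, a nonsingular integral ternary quadratic form has $O((B_1B_2B_3)^{1/3+\ve})$ primitive zeros with $|x_i|\le B_i$.

We also need a variant of the estimates for conics in \cite{HB,BHB}. The last step of its proof is Heath-Brown's use of an auxiliary prime.

\begin{lem}\label{lem:conic}
Let $R$ be a primitive quadratic form on $\Z^2$ of discriminant $\Delta\ne0$, and let $n$ be a squarefree integer. Let $\Omega$ be an ellipse centred at $0$ of area $A$, and put $V=\sup_\Omega|R|$. Suppose that $|\Delta|,|n|,V,A^{\pm1}\le T^{O(1)}$. Then the number of primitive $u\in\Omega\cap\Z^2$ with $R(u)\in n\Q^{\times2}$ is
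\[
\ll T^\ve(1+AV^{-1/2}).
\]
\end{lem}
\begin{proof}
Write $R(u)=nz^2$ with $z$ a positive integer. For two solutions put
\[
b=R(u+u')-R(u)-R(u')-2nzz'.
\]
This is the pairing of two isotropic vectors of the nonsingular ternary form $R-nz^2$. So $b=0$ only if $u=u'$.

For $v=\infty$ and for each prime $v\mid\Delta$, choose coordinates in which $R=\alpha(X^2-\rho Y^2)$, where $|\rho|_v\le1$, and $|X|_v,|Y|_v\le1$ on all solutions. At a prime, we take $\alpha$ to be a unit and $\rho$ to be $\Delta/4$ times a unit. At $\infty$, we take $\Omega$ to be the unit disc, so that $|\alpha|=V$ and $|\rho|\asymp|\Delta|A^2/V^2$.

Let $c_v=1$ for odd primes and $c_v=100$ otherwise. Put the solutions with $|X|_v^2\le c_v|\rho|_v$ in one class. The others satisfy
\[
z=\pm\sqrt{\alpha/n}\,X\bigl(1+O(\rho/X^2)\bigr).
\]
Sort them by this sign and by $|X|_v$, using dyadic intervals if $v=\infty$. For two solutions in the same class we get $|b|_v\ll|\alpha\rho|_v$, with implied constant $1$ at odd primes.

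Taking all $v$ together, we have $O(T^\ve)$ classes. Within each class, $b/\Delta$ has bounded denominator and is $O(A^2/V)$.

Choose a prime $\ell\nmid2n\Delta$ larger than a suitable multiple of $AV^{-1/2}$, with $\ell\ll T^\ve(1+AV^{-1/2})$. Suppose that two solutions in one class reduce to the same point of the conic modulo $\ell$. Then $(u',z')-\nu(u,z)\in\ell\Z^3$ for some $\nu$ prime to $\ell$. Evaluating the ternary form at this vector gives $\ell^2\mid b$, and hence $b=0$. So each class has at most $\ell+1$ members.
\end{proof}

\subsection{The pencil of a Hessian}

For $F\in\cB$, let $H=H_0x^2+H_1xy+H_2y^2$ be the primitive part of its Hessian, and put $\Delta_H=|\Delta(H)|$. The Hessian has discriminant $-3\Disc F$ and norm $O(T^2)$. A prime $p\ge5$ divides it exactly when $p\mid f(K)$. Hence $\Delta_H$ is $d(K)$ times a bounded power of $2$ and a bounded power of $3$, and $\|H\|^2\asymp\Delta_H$.

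Fix such an $H$, and factor it as $H=l_1l_2$ over $\overline\Q$. Then $F$ lies in the lattice $\Lambda_H$ of integral forms in the span of $l_1^3$ and $l_2^3$. In terms of coefficients $(a_0,a_1,a_2,a_3)$, this lattice is defined by
\begin{equation}\label{eq:apolar}
3a_0H_2-a_1H_1+a_2H_0=a_1H_2-a_2H_1+3a_3H_0=0.
\end{equation}
The minors of this system include $3H_0^2$, $3H_2^2$ and $H_1^2-H_0H_2$, so their greatest common divisor divides $3$. The system is covariant under $(x,y)\mapsto(tx,y/t)$. Thus $\Lambda_H$ has covolume $\asymp\|H\|^2$. Relative to $\Lambda_H$, the ellipse $\|F\|\le c_0T$ has area $A\asymp T^2/\Delta_H$. In particular it contains $O(T^2)$ primitive forms.

Let $g$ be a primitive quadratic form with $\Delta(g)\neq0$. Then $F\mapsto\Res(F,g)$ is a quadratic form on $\Lambda_H$. Write it as $e_gR_g$, with $e_g\ge1$ and $R_g$ primitive.

\begin{lem}\label{lem:content}
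The supremum of $|R_g|$ on the ellipse is $\asymp T^2\|g\|^3/e_g$. Every prime factor of $e_g$ divides $\Delta_H$, and
\[
e_g\ll\Delta_H^{3/2}\gcd(\Delta_H,\Delta(g))^{3/2}.
\]
\end{lem}
\begin{proof}
Up to normalization, $\Res(F,g)$ is the product of the values of $F$ at the two roots of $g$. Since $\|H\|^2\asymp\Delta_H$, the angle between $l_1$ and $l_2$ is bounded below. So evaluation at a normalized root has norm $\asymp1$ on the pencil. This gives the first claim.

Over $\overline\Z_p$, take $l_1,l_2$ and the root vectors $\alpha$ of $g$ to be primitive. By Gauss's lemma,
\[
v_p(e_g)\le\sum_\alpha3\min\bigl(v_p(l_1(\alpha)),v_p(l_2(\alpha))\bigr).
\]
Each term is at most $\frac32v_p(\Delta_H)$. A term vanishes unless $\alpha$ reduces to a double root of $H$. If $p\nmid\Delta(g)$, this happens for at most one $\alpha$. Since $v_p(\Delta_H)\le1$ for $p\ge5$, the other claims follow.
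\end{proof}

\subsection{Proof of Theorem \ref{thm:pencil}}\label{sec:proofpencil}

Let $n(H)$ be the number of pairs $(F,\delta)$ in which $F\in\cB$ has primitive Hessian $H$ and $\delta\in\Sel(K)$. We shall prove
\begin{equation}\label{eq:nH}
n(H)\ll\begin{cases}t^2T^{2+\ve}&\text{if }H_0\ne0,\\ T^{2+\ve}&\text{if }H_0=0.\end{cases}
\end{equation}

This suffices. For $d(K)\le D$ we have $\|H\|\ll D^{1/2}$. If $H_0\ne0$, then $t^2\ll D^{1/2}$, and there are $O(D^{3/2})$ possible forms $H$. If $H_0=0$, then $\Delta_H$ is a square, so $d(K)=1$, and there are $O(t^2)$ possible forms $H$. By Lemma \ref{lem:reduction}, the fields with $d(K)\le D$ and $T^4\le|\Disc K|<16T^4$ therefore contribute $O(D^{3/2}T^{2+\ve})$. Since $T^2\ll D^{1/2}C$, the theorem follows.

To prove \eqref{eq:nH}, attach to each pair a representative $q=cg$ of $\delta$ of least norm. By Lemma \ref{lem:selmer}(2), the pairs with $\delta=\pm1$ or $g=\pm H$ number $O(T^2)$, and we discard them. For the rest, $\Delta(g)\neq0$, and $(F,g)$ determines $\delta$ up to sign. We restrict to a dyadic range $\|g\|\asymp B$ with $1\ll B\ll Q$. Then $c\ll Q/B$.

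\subsubsection{Contribution of nondegenerate $R_g$}
By \eqref{eq:norm}, $|\Res(F,q)|$ is a square, so $R_g(F)\in\pm ce_g\Q^{\times2}$. By Lemmas \ref{lem:conic} and \ref{lem:content}, the number of $F$ for given $c$ and $g$ is
\[
\ll T^\ve\Bigl(1+\frac{T e_g^{1/2}}{\Delta_HB^{3/2}}\Bigr)\ll T^\ve\gcd(\Delta_H,\Delta(g))^{1/2}(Q/B)^{3/2}.
\]
By Lemma \ref{lem:disc}, the sum of $\gcd(\Delta_H,\Delta(g))^{1/2}$ is $O(T^\ve B^3)$ over the forms with $g(1,0)\neq0$. It is $O(T^\ve B^2t^2)$ over the forms with $g(1,0)=0$. Now sum over $c$. The first kind contributes $O(T^\ve Q^3)=O(T^{2+\ve})$, and the second kind contributes $O(t^2T^{2+\ve})$.

The latter bound must be improved when $H_0=0$. In that case write $g=y\,l$ and $H=y\,l'$, where $\Res(l,l')\ne0$. Let $p\ge5$ divide $c$. Since $d(K)=1$, Lemma \ref{lem:selmer}(4) shows that $p$ is totally ramified. Hence $g(\theta)\fj^{-2}$ has odd valuation above $p$, and $g$ vanishes at the triple root of $F$ modulo $p$. By \eqref{eq:apolar}, so does $H$. It follows that $p$ divides $F(1,0)\Res(l,l')$.

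As $0<|F(1,0)|\ll T/t^3$, the number of possible $c$ for given $g$ is
\[
\ll T^\ve\min(Q/B,\,T/t^3)\le T^\ve(Q/B)^{1/2}(T/t^3)^{1/2}.
\]
So this contribution is $O(T^\ve Q^2T^{1/2}t^{1/2})=O(T^{2+\ve})$.

\subsubsection{Contribution of degenerate $R_g$}
Here the evaluations at the two roots of $g$ are proportional on the pencil, so $g$ divides a nonzero member of the pencil. Writing $g=\alpha l_1^2+\beta l_1l_2+\gamma l_2^2$, we get $\beta^2=\alpha\gamma$. This is a nonsingular conic over $\Q$, and it has $O(1)$ points with $g(1,0)=0$. Its other points occur only if $B\gg t^2$. By the uniform bound for conics, there are $O(T^\ve B)$ forms $g$ in all.

Fix one of them, and write $R_g=\pm L^2$ with $L$ a primitive linear form on $\Lambda_H$. By Lemma \ref{lem:content}, the supremum $V$ of $|L|$ on the ellipse satisfies
\[
TB^{3/2}\Delta_H^{-3/2}\ll V\ll TB^{3/2}.
\]
Above a prime $p\nmid\Delta_H$, the restriction of $F$ to $Z(g)$ is $L(F)$ times a nowhere vanishing section. By Lemma \ref{lem:selmer}(3), the nonzero integer $L(F)$ is therefore a square times a divisor of $c\,\Delta_H\Delta(g)$. As $c$ varies, this leaves $O(T^\ve(VQ/B)^{1/2})$ possible values of $L(F)$.

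Each value is taken at $O(1+A/V)$ lattice points of the ellipse. Hence the number of $F$ is
\[
\ll T^\ve\Bigl(\frac{VQ}B\Bigr)^{1/2}\Bigl(1+\frac{T^2}{\Delta_HV}\Bigr)\ll T^\ve\bigl(T+T^2B^{-5/4}\bigr).
\]
Summing over $g$, we obtain $O(T^{2+\ve})$. This proves \eqref{eq:nH}, and with it Theorem \ref{thm:pencil}.

\end{document}
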